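\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\sC}{{\mathcal C}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BH}{{\mathbb H}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}

\title[Lagrangian fibrations at arbitrary singular fibers]{Local structure of Lagrangian fibrations at arbitrary singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

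\begin{abstract}
We classify projective holomorphic Lagrangian fibrations in a neighborhood of an arbitrary fiber, with no restriction on its singularities, on the type of the polarization, or on the singularities of the discriminant. The fiber carries a finite amount of extra structure, which we call a marking. We show that the marked fiber has a smooth universal deformation, whose base is the space of $2$-jets of functions of $n$ variables modulo constants. The Lagrangian fibrations with this marked fiber are exactly the pull-backs of the universal deformation by the $2$-jet of a holomorphic potential function. The potential is an arbitrary function vanishing to order three, and it is unique up to a finite linear group.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a holomorphic symplectic manifold of dimension $2n$, and let $f:M\to B$ be a Lagrangian fibration over an $n$-dimensional complex manifold, with discriminant $D\subset B$. Near a smooth polarized fiber, $f$ is described by a single function: its period matrix is a Hessian, and every Hessian with positive imaginary part occurs (\cite{DM}). Over a general point of $D$, the fibers were classified in the manner of Kodaira by Matsushita \cite{Ma2} and by Hwang and Oguiso \cite{HO1}, \cite{HO2}; see Kim \cite{Ki} for the most complete form of this classification. When such a fiber is stable and the polarization is principal, Hwang and Oguiso \cite{HO3} also determined the fibration around it. They showed that in suitable coordinates the period matrix is
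\begin{equation}\label{e.HO}
\theta_{ij}=\frac{\partial^2\Psi}{\partial z_i\partial z_j}+\delta_{in}\delta_{jn}\frac{\ell}{2\pi\sqrt{-1}}\log z_n
\end{equation}
with $\Psi$ holomorphic, and they constructed a fibration from each $\Psi$ satisfying the positivity condition. They left the general case open. For fibers over singular points of $D$, there are by now general theorems on group actions and on cohomology (\cite{Ma3}, \cite{Sc}, \cite{CKS}), but to our knowledge no description of the fibration.

The purpose of this paper is to give such a description at every point of $B$. We assume only that $f$ is projective near the point. This holds for Lagrangian fibrations of compact hyperk\"ahler manifolds (\cite{Cam}). By the recent proof of the SYZ conjecture (\cite{EM}), these occur in every deformation class with $b_2\geq 5$.

The fibers in question include compactified Jacobians of curves on K3 surfaces and nilpotent cones of Hitchin systems. We do not attempt to list them. We take the fiber $Y=f^{-1}(b)$ as given, and ask for all the fibrations around it. Besides its polarization, the scheme $Y$ inherits $n$ commuting vector fields and the first-order data of a primitive of $\omega$. We call the resulting object $\bY$ the {\em marked fiber} (Definition \ref{d.marked}). It is an algebraic object depending on finitely many parameters. Our main theorem says that the only further invariant of the fibration is a potential function.

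Write $\fm$ for the maximal ideal of $\C\{z_1,\ldots,z_n\}$ and ${\rm Sym}_n$ for the space of symmetric $n\times n$ matrices.

\begin{theorem}\label{t.1}
Let $\bY$ be the marked fiber of a $2n$-dimensional polarized Lagrangian fibration at any point of the base. Then $\Gamma={\rm Aut}(\bY)$ is finite. There are a linear action of $\Gamma$ on $\C^n$, a neighborhood $J$ of the origin in
$$\{(z,p,q)\}=\C^n\times\C^n\times{\rm Sym}_n,$$
and a flat projective family $\pi:\sY\to J$ with central fiber $Y$, with the following properties. For a holomorphic function $\Psi(z)$, let $M_\Psi$ be the pull-back of $\sY$ by
$$j^2\Psi:\; z\longmapsto\Big(z,\ \frac{\partial\Psi}{\partial z_i},\ \frac{\partial^2\Psi}{\partial z_i\partial z_j}\Big).$$
\begin{itemize}
\item[(i)] If $\Psi$ is defined on a polydisk and $j^2\Psi$ takes values in $J$, then $M_\Psi$ is smooth, and it has a symplectic form making it a polarized Lagrangian fibration over the polydisk.
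\item[(ii)] Up to isomorphism, the germs of polarized Lagrangian fibrations with marked fiber $\bY$ are exactly the $M_\Psi$ with $\Psi\in\fm^3$. Two such germs $M_\Psi$ and $M_{\Psi'}$ are isomorphic if and only if $\Psi'=\Psi\circ\gamma$ for some $\gamma\in\Gamma$.
\item[(iii)] There are a proper analytic subset $\Delta$ of the $(z,p)$-space and multi-valued Darboux coordinates $(a,a^D)$ on its complement, both independent of $\Psi$, such that the discriminant and the action variables of $M_\Psi$ are the restrictions of $\Delta$ and of $(a,a^D)$ to the graph of $d\Psi$.
\end{itemize}
\end{theorem}

In intrinsic terms, the base of a Lagrangian fibration is a Lagrangian submanifold in a germ of a symplectic manifold $S$ which depends only on $\bY$. The fibrations with marked fiber $\bY$ correspond to the Lagrangian germs in $S$ with a given tangent plane. For projective fibrations, (\ref{e.HO}) is the special case of (iii) in which $\Delta=\{z_n=0\}$ and $a=z$ (Example I in Section 5). We draw two further consequences. Every singular fiber of a Lagrangian fibration also occurs in a Lagrangian fibration with maximal variation and very general abelian fibers (Corollary \ref{c.generic}). Moreover, fibrations which are formally isomorphic along a fiber are isomorphic near it (Corollary \ref{c.formal}).

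The toroidal construction used in \cite{HO3} is not available for a general singular fiber. We obtain $\sY$ instead as the universal deformation of $\bY$. The main point is that the marking removes the excess deformations which a singular, non-reduced scheme usually has. The first-order deformations of $\bY$ are computed by a complex built from the structure sheaf alone (Proposition \ref{p.kappa}). By a theorem of Matsushita, the cohomology of this complex is as large at a singular fiber as at a smooth one. Smoothness of the parameter space then follows from a dimension count, and no question of convergence arises.

Several ideas come from elsewhere. The complex just mentioned is the one used by Sevenheck and van Straten \cite{SvS} and by Garay and van Straten \cite{GvS} for Lagrangian singularities and integrable systems. The marking was modeled on the derived symplectic reduction of $M$ by its Hamiltonian flows (\cite{PTVV}, \cite{Cal}), although no derived geometry is used below. The manifold $S$ is an analogue of the symplectic base of the versal deformation of an irreducible plane curve singularity, found by Givental and Varchenko \cite{GV}. That a function on the base should deform the potential is a familiar principle in Seiberg--Witten theory (see \cite{ALLM}). In the real category, a classification by a power series was given for focus-focus fibers by V\~u Ng\d{o}c \cite{VN}.

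\section{Marked fibers}

\begin{definition}\label{d.germ}
A {\em polarized Lagrangian fibration} is a proper flat morphism $f:M\to B$ with connected fibers, from a holomorphic symplectic manifold $(M,\omega)$ of dimension $2n$ to a complex manifold of dimension $n$, whose smooth fibers are Lagrangian, together with an $f$-ample line bundle $L$. We consider its germ along the scheme-theoretic fiber $Y=f^{-1}(b)$. An {\em isomorphism} of germs is a biholomorphism which covers a biholomorphism of the base germs and preserves $\omega$ and the integral class $c_1(L)$.
\end{definition}

Replacing $L$ by a power, we make the following assumption for all polarized germs.

\medskip
({\em Assumption}) $L|_Y$ is very ample and has no higher cohomology. The base $B$ is a small ball centered at $b$, and $Y\subset M$ is a homotopy equivalence.
\medskip

Let $u_1,\ldots,u_n$ be coordinates on $B$ centered at $b$, regarded also as functions on $M$. We also write $\fm$ for the ideal of $b$ in $\sO_B$. For a $1$-form $\alpha$ on $B$, define the vector field $H_\alpha$ by $\iota_{H_\alpha}\omega=f^*\alpha$, and put $H_i=H_{du_i}$. The $H_i$ commute and annihilate the $u_j$. If $(l_{\mu\nu})$ is a cocycle defining $L$ and $v$ is a vector field, let $c_L(v)\in H^1(\sO)$ be the class of $(v(l_{\mu\nu})/l_{\mu\nu})$.

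The following is a theorem of Matsushita (\cite{Ma3}; see \cite{Sc} for the analytic setting). We recall the proof, since we need the particular map.

\begin{proposition}\label{p.mat}
The map $\alpha\mapsto c_L(H_\alpha)$ and the cup product give isomorphisms $\Omega^k_B\cong R^kf_*\sO_M$ for all $k$. In particular these direct images commute with base change.
\end{proposition}

\begin{proof}
The maps are isomorphisms over $B\setminus D$. The composite
$$\Omega^n_B\to R^nf_*\sO_M\cong R^nf_*K_M\to K_B,$$
in which the last arrow is the trace, is multiplication by a non-zero constant over $B\setminus D$, hence over $B$. Pairing with $\Omega_B^{n-k}$ therefore shows that $\Omega^k_B$ is a direct summand of $R^kf_*\sO_M$. The complement is a torsion sheaf. It vanishes because $R^kf_*K_M$ is torsion-free, by Koll\'ar's theorem in its analytic form \cite{Ta}.
\end{proof}

\begin{lemma}\label{l.weak}
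Two polarized germs $(M,\omega,L)$ and $(M',\omega',L')$ are isomorphic if and only if there is a biholomorphism $h:M\to M'$, covering one of the base germs, such that $h^*L'\cong L$ and such that $h^*\omega'$ and $\omega$ define the same vector fields $H_\alpha$.
\end{lemma}

\begin{proof}
The flow $\tau_t$ of $H_\alpha$ is complete, and $\tau_t^*\omega=\omega+tf^*d\alpha$. The derivative of $\tau_t^*L$ with respect to $t$ is $c_{\tau_t^*L}(H_\alpha)$. This equals $c_L(H_\alpha)$ over $B\setminus D$, hence over $B$. So $\tau_1^*L\otimes L^{-1}$ is the exponential of $c_L(H_\alpha)$. By Proposition \ref{p.mat}, every line bundle with the same Chern class as $L$ has the form $\tau_1^*L$. Composing an isomorphism with such a flow gives $h$.

Conversely, let $h$ be given. The form $h^*\omega'-\omega$ is closed and is annihilated by the $H_i$. Over $B\setminus D$ it is therefore the pull-back of a closed $2$-form. If $c$ is a curvature form of $L$, this $2$-form is a constant multiple of the closed $(2,0)$-current $f_*((h^*\omega'-\omega)\wedge c^n)$, so it extends holomorphically to $B$. Write it as $d\alpha$. Then $h\circ\tau_{-1}$ is an isomorphism.
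\end{proof}

By a {\em primitive} of $\omega$ we mean a holomorphic principal $\C$-bundle $N\to M$ with a holomorphic connection form $\eta$ whose curvature $d\eta$ is $\omega$.

\begin{proposition}\label{p.prim}
The form $\omega$ has a primitive. The restriction of a primitive to $Y$ determines a class in $H^1(Y,\C)$. Up to isomorphism, exactly one primitive has class zero.
\end{proposition}

\begin{proof}
Choose a smooth proper hypercovering $Y_\bullet\to Y$ in which $Y_0$ is a resolution of $Y_{\rm red}$. Then $H^*(Y_\bullet,\C)=H^*(Y,\C)=H^*(M,\C)$ by \cite{De}. By \cite[Theorem 1]{Ma1}, $\omega$ pulls back to zero on $Y_0$, hence on every $Y_k$. So $[\omega]=0$ in $H^2(M,\C)$.

On a fine covering of $M$, write $\omega=d\eta_\mu$ and $\eta_\nu-\eta_\mu=d\varphi_{\mu\nu}$. The coboundary of $(\varphi_{\mu\nu})$ is a constant cocycle representing $\pm[\omega]$. After adding constants, $(\varphi_{\mu\nu})$ is a cocycle, and it defines a primitive. The pull-back of a primitive to $Y_\bullet$ is flat, so it has a class in $H^1(Y_\bullet,\C)$. Two primitives differ by a flat bundle, that is, by an element of $H^1(M,\C)=H^1(Y_\bullet,\C)$.
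\end{proof}

We call the primitive of class zero {\em normalized}. The next definition describes what a primitive induces on a fiber, without reference to $M$.

\begin{definition}\label{d.chart}
Let $X\to T$ be a flat morphism of complex spaces whose fibers are local complete intersections of dimension $n$. Let $v_1,\ldots,v_n$ be commuting vector fields on $X$ over $T$. All maps and forms in this definition are relative to $T$.

A {\em chart} on an open subset $U\subset X$ consists of a closed embedding of $U$ in a space $Z$ smooth over $T$, with ideal $I$; a principal $\C$-bundle $N\to Z$ with a connection form $\eta$, of curvature $\sigma$; and functions $u_1,\ldots,u_n\in I$. We require
\begin{align}
e_i&:=\iota_{v_i}\sigma-du_i\in I\,\Omega^1_{Z/T},\label{e.L1}\\
e_{ij}&:=\sigma(v_i,v_j)+v_i(u_j)-v_j(u_i)\in I^2.\label{e.L2}
\end{align}
Here the $v_i$ are locally extended to $Z$.

A {\em transition} from a chart $(Z',N',\eta',u')$ on $U$ to a chart $(Z,N,\eta,u)$ on $U$ is a $\C$-equivariant map $\Phi:N'\to N$, defined near $U$ and covering a map $g:Z'\to Z$ which is the identity on $U$, such that
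\begin{equation}\label{e.trans}
\beta:=\Phi^*\eta-\eta'\in I'\,\Omega^1_{Z'/T},\qquad g^*u_i\equiv u_i'-\beta(v_i)\pmod{I'^2}.
\end{equation}
If two transitions agree over $U$, their difference is a vector field with coefficients in $I'/I'^2$. They are called {\em equivalent} if $\eta$ vanishes on this vector field.

A {\em Liouville structure} on $X/T$ is an atlas of charts, with transitions on the overlaps given locally and up to equivalence, satisfying the cocycle condition. An isomorphism of Liouville structures is a compatible system of such transitions between two atlases.
\end{definition}

If the extensions of the $v_i$ are changed by vector fields $w_i$ with coefficients in $I$, then $e_{ij}$ changes modulo $I^2$ by
\begin{equation}\label{e.lift}
e_i(w_j)-e_j(w_i).
\end{equation}
So (\ref{e.L1}) and (\ref{e.L2}) do not depend on the extensions. They are also preserved when $(\eta,u_i)$ is replaced by $(\eta+\beta,u_i-\beta(v_i))$ with $\beta\in I\Omega^1_{Z/T}$. Indeed, $e_i$ changes by the Lie derivative $L_{v_i}\beta\in I\Omega^1_{Z/T}$, and $e_{ij}$ changes by $-\beta([v_i,v_j])\in I^2$. By (\ref{e.trans}), equivalence of transitions is compatible with composition.

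\begin{lemma}\label{l.ambient}
Let $\Phi$ be a transition covering $g:Z'\to Z$, and let $g':Z'\to Z$ be another map which is the identity on $U$. Locally there is a transition which covers $g'$ and is equivalent to $\Phi$, and it is unique modulo $I'^2$. Consequently a Liouville structure can be written with any prescribed local embeddings and any prescribed maps between them.
\end{lemma}

\begin{proof}
In local coordinates, write $g'=g+w$, where $w$ has coefficients in $I'$. Let $W$ be the horizontal lift of $w$. The only candidate modulo $I'^2$ is $\Phi'=\Phi+W$. Taylor's formula gives
\begin{align*}
\Phi'^*\eta&\equiv\Phi^*\eta+\iota_w\sigma \pmod{I'^2\Omega^1+I'dI'},\\
g'^*u_i&\equiv g^*u_i+du_i(w)\pmod{I'^2}.
\end{align*}
By (\ref{e.L1}), $du_i(w)\equiv-(\iota_w\sigma)(v_i)$ modulo $I'^2$. So $\Phi'$ is a transition.

Maps extending the identity of $U$ exist locally in both directions between $Z$ and $Z'$, and the pull-back of a chart by such a map is a chart. A transition covering a self-map of $Z$ is equivalent to one covering the identity, which is invertible. Thus every transition is invertible up to equivalence, and the last assertion follows.
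\end{proof}

\begin{definition}\label{d.marked}
Let $(N,\eta)$ be the normalized primitive of $\omega$. Then $(M,N,\eta,u)$ is a chart on $Y$ for the vector fields $H_i$. We call it the {\em reference chart}. The {\em marked fiber} $\bY$ consists of the scheme $Y$, the space $\fg$ of vector fields on $Y$ spanned by the $H_i$, and the isomorphism classes of $L|_Y$ and of the Liouville structure defined by the reference chart. An isomorphism of marked fibers is an isomorphism of schemes which preserves these data.
\end{definition}

By Proposition \ref{p.mat}, $\dim\fg=n$. A change of basis of $\fg$ acts on the $u_i$ by the same matrix. The definition also works in families. The family $M\to B$, embedded as a graph in $M\times B\to B$, has the chart
\begin{equation}\label{e.family}
(M\times B,\ N,\ \eta,\ u_i-t_i),
\end{equation}
where the $t_i$ are the coordinates on the second factor.

Let $\BP$ be the projective space in which $L$ embeds $Y$, and put $G={\rm Aut}(\BP)\times{\rm GL}_n$.

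\begin{proposition}\label{p.R}
There is a separated scheme $R$, locally of finite type over $\C$, whose points with values in a germ of a complex space $T$ are the triples consisting of a family $X\subset\BP\times T$, vector fields $v_1,\ldots,v_n$ as in Definition \ref{d.chart}, and an isomorphism class of Liouville structures, subject to the following conditions on the fibers:
\begin{itemize}
\item[(a)] $H^0(\sO)=\C$, and the embedding is given by the complete linear system of a line bundle without higher cohomology;
\item[(b)] the only automorphisms of the Liouville structure are the constant translations of $N$.
\end{itemize}
The group $G$ acts on $R$. The family {\rm(\ref{e.family})} defines a map $B\to R$. If $x$ is the image of $b$, the stabilizer of $x$ is $\Gamma={\rm Aut}(\bY)$.
\end{proposition}

\begin{proof}
The pairs $(X,v)$ satisfying (a) are parametrized by a scheme $R'$ which is affine over an open subscheme of the Hilbert scheme. Take $Z=\BP\times T$, and consider the complex $\sC^0\to\sC^1\to\sC^2$ on $X$ with
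$$\sC^0=\sO_Z/I^2,\qquad \sC^1=\frac{\Omega^1_{Z/T}\oplus(I/I^2)^n}{\{(\beta,-\beta(v_i))\mid\beta\in I\Omega^1_{Z/T}\}}.$$
The sheaf $\sC^2$ consists of the tuples $e_i\in\Omega^1_{Z/T}|_X$ and $e_{ij}=-e_{ji}\in\sO_Z/I^2$, depending on the extensions of the $v_i$ by the rule (\ref{e.lift}). The differentials are $\varphi\mapsto(d\varphi,0)$ and $(\eta,u)\mapsto(e_i,e_{ij})$. By Lemma \ref{l.ambient}, we may use charts in $Z$ with trivial bundles, and transitions covering the identity. Hence the isomorphism classes of Liouville structures form the group $\BH^1(X,\sC^\bullet)$, and the automorphisms of each form the group $\BH^0(X,\sC^\bullet)$.

Since $I/I^2$ is locally free on $X$, the $\sC^k$ are coherent, flat over $T$ and compatible with base change. The differentials are $\sO_T$-linear. So locally on $R'$ there is a finite complex $K^0\to K^1\to\cdots$ of free modules which computes $\BH^*(\sC^\bullet)$ after every base change (\cite[\S5]{Mu}). This includes analytic base changes, by GAGA applied to each $\sC^k$. Condition (b) says that $\dim\BH^0=1$, which is an open condition. Where it holds, we may take $K^0$ of rank one. It is then generated by the cocycle $1$, so $K^0\to K^1$ is zero. Thus $\BH^1$ is represented by the closed subscheme $\ker(K^1\to K^2)$ of the total space of $K^1$. This gives $R$.

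The fiber $Y$ satisfies (a). For (b), compute with $Z=M$. We have $H^0(\sO_M/I^2)=\sO_B/\fm^2$. If an element $\varphi$ of this space satisfies $d\varphi\in I\Omega^1_M$, then $H_{d\varphi}$ vanishes on $Y$, and $\varphi$ is constant by Proposition \ref{p.mat}. Finally, by (a), an isomorphism preserving the polarization is induced by a unique projective transformation.
\end{proof}

Let $R^o\subset R$ be the open subset where $X$ is smooth and the $v_i$ form a frame of its tangent bundle. Then $X$ is an abelian variety without a chosen origin. Taking $Z=X$, we see that a Liouville structure on $X$ is a flat $\C$-bundle, that is, a class
$${\bf a}\in H^1(X,\C).$$
Polarized abelian varieties have $n(n+1)/2$ moduli. Therefore $R^o$ has pure dimension
\begin{equation}\label{e.dim}
d=\dim G+2n+\frac{n(n+1)}2 .
\end{equation}
The map $B\to R$ sends $B\setminus D$ into $R^o$, so $x$ lies in the closure of $R^o$.

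\section{Deformations of marked fibers}

Commuting vector fields $v_1,\ldots,v_n$ spanning $\fg$ define a Koszul complex
$$\sK(\sO):\quad\sO\to\fg^*\otimes\sO\to\wedge^2\fg^*\otimes\sO\to\cdots.$$
A \v Cech $1$-cocycle of $\sK(\sO)$ is a pair $(g_{\mu,i},\varphi_{\mu\nu})$ in which $(\varphi_{\mu\nu})$ is a cocycle of $\sO$ and
\begin{equation}\label{e.cocycle}
v_i(g_{\mu,j})=v_j(g_{\mu,i}),\qquad g_{\nu,i}-g_{\mu,i}=v_i(\varphi_{\mu\nu}).
\end{equation}
Over $R^o$, the complex $\sK(\sO)$ is the relative de Rham complex.

\begin{lemma}\label{l.V}
Let $T$ be a smooth germ with a map to $(R,x)$ whose image meets $R^o$, and let $\pi:X\to T$ be the induced family. Then $\sV=R^1\pi_*\sK(\sO_X)$ is locally free of rank $2n$, commutes with base change, and lies in an exact sequence
$$0\to F\to\sV\to R^1\pi_*\sO_X\to0,\qquad F=\fg^*\otimes\sO_T.$$
It has a non-degenerate alternating form $Q$ for which $F$ is Lagrangian. Over $R^o$, the triple $(\sV,F,Q)$ is the first de Rham cohomology with its Hodge filtration and its flat polarization.
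\end{lemma}

\begin{proof}
By Proposition \ref{p.mat}, the products of the classes $c_L(v_i)$ give a basis of $H^*(Y,\sO_Y)$. They extend over $T$. So $R^k\pi_*\sO_X\cong\wedge^k\fg\otimes\sO_T$, compatibly with base change. The spectral sequence of $\sK(\sO_X)$ has the free terms $E_1^{j,k}=\wedge^j\fg^*\otimes R^k\pi_*\sO_X$. It degenerates on the dense open set lying over $R^o$, hence everywhere. This gives the first assertion, and also $R^2\pi_*\sK(\sO_X)=\wedge^2\sV$.

Evaluation on the $v_i$ maps $\Omega^\bullet_{X/T}$ to $\sK(\sO_X)$. It sends the first Chern class of $L$ to a section of $\wedge^2\sV$. This section has zero image in $\wedge^2(\sV/F)$, and its component in $F\otimes\sV/F$ is a non-zero multiple of the isomorphism $c_L$. So it is non-degenerate, and we let $Q$ be its inverse.
\end{proof}

Take $T=B$, and let $I=\fm\sO_M$ be the ideal of $Y$. By base change,
$$E:=\BH^1(Y,\sK(\sO_M/I^2))=\sV\otimes\sO_B/\fm^2,\qquad\dim E=2n(n+1).$$

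\begin{proposition}\label{p.kappa}
There is a linear map $\kappa:T_xR\to E$ whose kernel is the tangent space of the ${\rm Aut}(\BP)$-orbit of $x$. It maps the Lie algebra $\mathfrak{gl}_n$ of the second factor of $G$ isomorphically onto $\fm/\fm^2\otimes F_b$.
\end{proposition}

\begin{proof}
Let $A={\rm Spec}\,\C[\epsilon]/(\epsilon^2)$. A vector $\xi\in T_xR$ gives a deformation $Y_\epsilon\to A$ with vector fields and a Liouville structure. Cover $Y$ by small Stein open sets $U_\mu\subset M$. Extend $Y\cap U_\mu\subset U_\mu$ to an embedding of the corresponding part of $Y_\epsilon$ in $U_\mu\times A$, with ideal $I_\epsilon$. Since $Y_\epsilon$ is a flat family of local complete intersections, we have
$$I_\epsilon\cap\epsilon\sO=\epsilon I,\qquad I_\epsilon^2\cap\epsilon\sO=\epsilon I^2.$$

By Lemma \ref{l.ambient}, the Liouville structure has a chart on $U_\mu\times A$. Its reduction modulo $\epsilon$ is related to the reference chart by a transition covering the identity. This transition is described by a function, a form in $I\Omega^1$ and $n$ elements of $I^2$. Lift them to $\sO$, $I_\epsilon\Omega^1$ and $I_\epsilon^2$, and modify the chart accordingly. It then takes the form
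$$(U_\mu\times A,\ N,\ \eta+\epsilon\eta_\mu,\ u_i-\epsilon g_{\mu,i}).$$
Pull it back by $1+\epsilon W$, where $W$ is the horizontal lift of the vector field $w$ with $\iota_w\omega=-\eta_\mu$. This makes $\eta_\mu=0$.

The functions $u_i-\epsilon g_{\mu,i}$ generate $I_\epsilon$. By (\ref{e.L1}), their Hamiltonian vector fields extend the deformed $v_i$. With these extensions, (\ref{e.L2}) says that their Poisson brackets lie in $I_\epsilon^2$. That is,
\begin{equation}\label{e.c1}
H_i(g_{\mu,j})\equiv H_j(g_{\mu,i})\pmod{I^2}.
\end{equation}

By Lemma \ref{l.ambient}, the transition from the chart $\mu$ to the chart $\nu$ can be written as $1+\epsilon W$, where $W$ is an invariant vector field on $N$ over a vector field $w$. Put $\varphi_{\mu\nu}=\eta(W)$. The conditions (\ref{e.trans}) become
$$\beta:=\iota_w\omega+d\varphi_{\mu\nu}\in I\Omega^1,\qquad g_{\nu,i}-g_{\mu,i}\equiv w(u_i)+\beta(H_i)\pmod{I^2}.$$
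Since $w(u_i)=\omega(H_i,w)=H_i(\varphi_{\mu\nu})-\beta(H_i)$, the second condition reads
\begin{equation}\label{e.c2}
g_{\nu,i}-g_{\mu,i}\equiv H_i(\varphi_{\mu\nu})\pmod{I^2}.
\end{equation}
By the first condition, $\varphi_{\mu\nu}$ modulo $I^2$ determines $w$ modulo $I$. So two such transitions are equivalent exactly when their functions $\varphi_{\mu\nu}$ agree modulo $I^2$. Composition adds these functions. Hence $(\varphi_{\mu\nu})$ is a cocycle modulo $I^2$. By (\ref{e.c1}) and (\ref{e.c2}), $(g,\varphi)$ is a cocycle of $\sK(\sO_M/I^2)$. We define $\kappa(\xi)$ to be its class.

Another choice of charts is related to the first by transitions of the same form, so it changes $(g,\varphi)$ by a coboundary. The construction can be carried out at once over the first infinitesimal neighborhood of $x$, so $\kappa$ is linear. It vanishes on the tangent space of the ${\rm Aut}(\BP)$-orbit, because it does not involve the embedding in $\BP$.

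Suppose that $\kappa(\xi)=0$. For a function $\psi$ on $U_\mu$, the vector field $W$ with $\eta(W)=\psi$ and $\iota_w\omega=-d\psi$ preserves $\eta$. Thus every coboundary is produced by a change of charts, and we may assume that $g$ and $\varphi$ vanish modulo $I^2$. Then $Y_\epsilon$, with its vector fields and its Liouville structure, is the trivial deformation. The deformation of $L$ is now given by an element of $H^1(Y,\sO_Y)=c_L(\fg)$. The infinitesimal automorphisms $1+\epsilon H_i$ preserve the vector fields, and they preserve the Liouville structure, as one sees by taking $\psi=-u_i$. Using them, we make the deformation of $L$ trivial too. Only the basis of $H^0(Y,L)$ is then deformed, so $\xi$ is tangent to the ${\rm Aut}(\BP)$-orbit.

Finally, a matrix $C\in\mathfrak{gl}_n$ replaces $u$ by $u+\epsilon Cu$. It gives the cocycle $(-Cu,0)$, which proves the last assertion.
\end{proof}

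Every cocycle $(g,\varphi)$ of $\sK(\sO_M/I^2)$ defines a first-order deformation of the scheme $Y$: glue the zero sets of the $u_i-\epsilon g_{\mu,i}$ by the Hamiltonian vector fields of $-\varphi_{\mu\nu}$. The obstruction to extending $L$ to this deformation gives a linear map
$$o:E\to H^2(Y,\sO_Y),\qquad o\circ\kappa=0.$$
For $c\in\sV_b$, write $\bar c$ for its image in $H^1(Y,\sO_Y)$.

\begin{lemma}\label{l.o}
An element $\sum_j u_jc_j$ of $\fm E$, with $c_j\in\sV_b$, defines a locally trivial deformation of $Y$ with Kodaira--Spencer class $-\sum_j\bar c_j\otimes H_j$. The restriction of $o$ to $\fm E$ is surjective.
\end{lemma}

\begin{proof}
Multiply a cocycle of $\sK(\sO_Y)$ representing $c_j$ by $u_j$, and sum over $j$. Then $g_{\mu,i}\in I$, so the local deformations are trivial. For a function $\chi$, the Hamiltonian vector field of $u_j\chi$ restricts to $\chi H_j$ on $Y$. This gives the first assertion. The obstruction is therefore $\pm\sum_j\bar c_j\cup c_L(H_j)$. These classes span $H^2(Y,\sO_Y)$ by Proposition \ref{p.mat}.
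\end{proof}

\begin{theorem}\label{t.smooth}
The scheme $R$ is smooth of dimension $d$ at $x$. The group $\Gamma$ is finite. The composite of $\kappa$ with $E\to E/\fm E=\sV_b$ is surjective.
\end{theorem}

\begin{proof}
Since $x$ lies in the closure of $R^o$, we have $\dim_xR\geq d$. Proposition \ref{p.kappa} and Lemma \ref{l.o} give
\begin{align*}
\dim T_xR&\leq\dim{\rm Aut}(\BP)+\dim\ker o\\
&=\dim{\rm Aut}(\BP)+2n(n+1)-\frac{n(n-1)}2=d.
\end{align*}
So $R$ is smooth at $x$, and equality holds throughout. In particular, the Lie algebra of ${\rm Aut}(\BP)$ injects into $T_xR$, and the image of $\kappa$ is $\ker o$. Since $\kappa$ is injective on $\mathfrak{gl}_n$, the Lie algebra of $G$ injects into $T_xR$. Hence the algebraic group $\Gamma$ is finite. Since $o$ is surjective on $\fm E$, its kernel surjects onto $E/\fm E$.
\end{proof}

Choose a $\Gamma$-invariant germ of a submanifold $J\subset R$ at $x$, complementary to the $G$-orbit. Let $\pi:\sY\to J$ be the family over it. Then $\dim J=2n+n(n+1)/2$, the subset $J^o=J\cap R^o$ is dense, and $G\times J\to R$ is a local isomorphism at $(1,x)$. This has the following consequence.

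\begin{corollary}\label{c.univ}
Every deformation of $\bY$ over a germ $(T,0)$ is induced by a map $(T,0)\to(J,x)$. Two such maps induce isomorphic families if and only if they differ by an element of $\Gamma$.
\end{corollary}

\begin{proof}
A choice of bases gives a map to $(R,x)$, which we project to $J$. If $\phi$ and $\phi'$ induce isomorphic families, then $\phi'=g\cdot\phi$ for some $g:T\to G$. Put $\gamma=g(0)\in\Gamma$. Then $\phi'=(g\gamma^{-1})\cdot(\gamma\phi)$, and the local injectivity of $G\times J\to R$ gives $\phi'=\gamma\phi$.
\end{proof}

We next extend the derivative of the class ${\bf a}$ across the singular fibers.

\begin{proposition}\label{p.theta}
A Liouville structure on $\pi:X\to T$ determines a section $\vartheta$ of $R^1\pi_*\sK(\pi^*\Omega^1_T)$, compatibly with base change. In the situation of Lemma \ref{l.V} it is a $1$-form on $T$ with values in $\sV$. It has the following properties.
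\begin{itemize}
\item[(1)] Over $R^o$ we have $\vartheta=\nabla{\bf a}$, for the Gauss--Manin connection $\nabla$ and a suitable choice of the sign of ${\bf a}$.
\item[(2)] For $\xi\in T_xR$, the vector $\vartheta(\xi)$ is $\kappa(\xi)$ modulo $\fm$.
\item[(3)] For the family {\rm(\ref{e.family})}, $\vartheta=(dt_1,\ldots,dt_n)$. So it maps $TB$ isomorphically onto $F$.
\end{itemize}
\end{proposition}

\begin{proof}
In each chart, lift the relative connection $\eta_\mu$ to an absolute connection $\tilde\eta_\mu$, with curvature $\tilde\sigma_\mu$. In this proof $d$ is the absolute differential. By (\ref{e.L1}) and (\ref{e.trans}), the forms
\begin{equation}\label{e.theta}
\tilde e_{\mu,i}=\iota_{v_i}\tilde\sigma_\mu-du_{\mu,i},\qquad\chi_{\mu\nu}=\Phi_{\mu\nu}^*\tilde\eta_\nu-\tilde\eta_\mu
\end{equation}
are, modulo $I$, sections of $\pi^*\Omega^1_T$. Equivalent transitions give the same $\chi_{\mu\nu}$ modulo $I$, by the Taylor expansion in Lemma \ref{l.ambient}. So $(\chi_{\mu\nu})$ is a cocycle.

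Write $\Phi_{\mu\nu}^*\tilde\eta_\nu-\tilde\eta_\mu=\beta+\chi$, with $\beta\in I\Omega^1_Z$ and $\chi\in\sO_Z\otimes\Omega^1_T$. By (\ref{e.trans}), modulo $I$ we have
$$\tilde e_{\nu,i}-\tilde e_{\mu,i}\equiv L_{v_i}\beta+\iota_{v_i}d\chi\equiv v_i(\chi_{\mu\nu}).$$
In a single chart, Cartan's formula gives
$$L_{v_i}\tilde e_j-L_{v_j}\tilde e_i=\iota_{[v_i,v_j]}\tilde\sigma-de_{ij},$$
which vanishes modulo $I$ by (\ref{e.L2}). Thus $(\tilde e,\chi)$ satisfies (\ref{e.cocycle}). Other lifts, or an isomorphic atlas, change it by a coboundary. Its class is $\vartheta$.

For (1), take $Z=X$. Then (\ref{e.theta}) is the description of the Gauss--Manin connection in \cite{KO}. For (2), use the charts in the proof of Proposition \ref{p.kappa}, with $\tilde\eta_\mu=\eta$. Then $\tilde e_{\mu,i}=g_{\mu,i}\,d\epsilon$ and $\chi_{\mu\nu}=\varphi_{\mu\nu}\,d\epsilon$. For (3), take $\tilde\eta=\eta$ in the single chart (\ref{e.family}).
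\end{proof}

For a symplectic manifold $S$, let ${\rm LG}(S)\to S$ be the bundle of Lagrangian planes in its tangent spaces.

\begin{theorem}\label{t.S}
The map $\vartheta:TJ\to\sV$ is surjective. Its kernel is tangent to the fibers of a submersion $\rho:J\to S$ onto a $2n$-dimensional germ, and $Q(\vartheta,\vartheta)$ descends to a symplectic form on $S$. The map
$$\lambda:J\to{\rm LG}(S),\qquad t\mapsto d\rho\,(\vartheta^{-1}(F_t)),$$
is a $\Gamma$-equivariant local isomorphism.
\end{theorem}

\begin{proof}
The family over $(R,x)$ is the pull-back of the one over $J$. So surjectivity follows from Theorem \ref{t.smooth} and Proposition \ref{p.theta} (2). The $2$-form $Q(\vartheta,\vartheta)$ is closed on $J^o$ by Proposition \ref{p.theta} (1), hence on $J$. Its kernel is $\ker\vartheta$. Therefore $\ker\vartheta$ is integrable, and the form descends to a symplectic form on the leaf space $S$. Since $F$ is Lagrangian, $\lambda$ is well defined. All these constructions are $\Gamma$-equivariant.

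The source and the target of $\lambda$ have the same dimension, and $\lambda$ commutes with the projections to $S$. It remains to prove that
$$d\lambda:\ker\vartheta\to{\rm Hom}(F,\sV/F)=R^1\pi_*\sO\otimes\fg$$
is injective at $x$. We pull $\lambda$ back to $R$ and compute along the map $B\to R$.

Extend a vector $\xi\in T_xJ\cap\ker\vartheta$ to a holomorphic section $\xi(t)$ of $\ker\vartheta\subset TR$ along $B$. This is a deformation of the family (\ref{e.family}) over $B\times A$. Carry out the construction of Proposition \ref{p.kappa} relative to $B$, with (\ref{e.family}) as the reference chart. It gives elements $\kappa(\xi(t))\in\sV\otimes\sO_B/\fm_t^2$ which depend holomorphically on $t$. Since $\vartheta(\xi(t))=0$, they have the form
$$\kappa(\xi(t))=\sum_j(u_j-t_j)\,c_j(t)$$
for holomorphic sections $c_j$ of $\sV$. We claim that
\begin{equation}\label{e.dl}
d\lambda(\xi(t))=\pm\sum_j\bar c_j(t)\otimes H_j .
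\end{equation}
Suppose first that $t\notin D$. In a flat frame of $\sV$, the section ${\bf a}$ gives local coordinates on $S$, and in these coordinates $\lambda$ is the Hodge filtration. Its derivative is the Kodaira--Spencer class of the abelian variety, which is given by Lemma \ref{l.o}. By continuity, (\ref{e.dl}) holds at $t=b$ as well.

If $d\lambda(\xi)=0$, then (\ref{e.dl}) gives $\kappa(\xi)\in\fm/\fm^2\otimes F_b$. By Proposition \ref{p.kappa}, $\xi$ is tangent to the $G$-orbit. Since it is also tangent to $J$, it is zero.
\end{proof}

\section{Construction of Lagrangian fibrations from potential functions}

The finite group $\Gamma$ acts symplectically on $S$ and preserves the plane $\lambda(x)$. Choose an invariant Lagrangian complement of this plane. The equivariant Darboux theorem then gives Darboux coordinates $(z,p)$ on $S$ such that $\lambda(x)=\{dp=0\}$, and such that $\Gamma$ acts linearly on $z$ and by the dual representation on $p$. A symmetric matrix $q$ defines the Lagrangian plane $dp=q\,dz$. By Theorem \ref{t.S}, $(z,p,q)$ are coordinates on $J$. From now on we represent $J$ by a small polydisk in these coordinates.

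Near each point of $Y$, the family $\sY\to J$ has a chart on $U\times J$, with $U$ open in $M$, which restricts over $x$ to the reference chart. This follows by the lifting argument at the beginning of the proof of Proposition \ref{p.kappa}. After shrinking, the $u_i$ generate the ideal of $\sY$, and $\sigma$ is non-degenerate on the fibers of $U\times J\to J$. We call such a chart {\em adapted}. Since $\pi$ is proper, we may assume that adapted charts cover $\sY$.

Let $\Psi$ be as in Theorem \ref{t.1} (i), and let $T\subset J$ be the image of $j^2\Psi$. It is the set of tangent planes of the Lagrangian submanifold $\{p=d\Psi\}$ of $S$. By the definition of $\lambda$,
\begin{equation}\label{e.int}
\vartheta\ \mbox{ maps the tangent bundle of $T$ isomorphically onto }F|_T.
\end{equation}
We now construct the symplectic form on $M_\Psi=\pi^{-1}(T)$.

\medskip
{\it (I) A closed $2$-form on $M_\Psi$.}
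\medskip

Restrict the adapted charts to $T$, and form the cocycle (\ref{e.theta}). By (\ref{e.int}), the class of $(\chi_{\mu\nu})$ in $\Omega^1_T\otimes R^1\pi_*\sO$ is zero. Since $T$ is Stein, $(\chi_{\mu\nu})$ is a coboundary. So we can change the lifts $\tilde\eta_\mu$ to make $\chi_{\mu\nu}$ vanish modulo $I$.

The transitions glue the restrictions of the $N_\mu$ to a principal $\C$-bundle $N_\Psi$ on $M_\Psi$. The $\tilde\eta_\mu$ now glue to a connection $\eta_\Psi$ on it. Let $\omega_\Psi$ be its curvature. By (\ref{e.cocycle}), the $\tilde e_{\mu,i}$ also glue. Since $\pi_*\sO=\sO_T$, they are the pull-backs of $1$-forms $\vartheta_i$ on $T$. These are the components of $\vartheta$, so they form a frame of $\Omega^1_T$ by (\ref{e.int}). In each chart $Z=U\times T$ we have
\begin{equation}\label{e.ham}
\iota_{v_i}\tilde\sigma=du_i+\vartheta_i\qquad\mbox{ along }M_\Psi.
\end{equation}

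\medskip
{\it (II) Smoothness and non-degeneracy.}
\medskip

\begin{proposition}\label{p.sympl}
The space $M_\Psi$ is smooth, $\omega_\Psi$ is a symplectic form, and $M_\Psi\to T$ is a polarized Lagrangian fibration.
\end{proposition}

\begin{proof}
Fix $y\in M_\Psi$ and an adapted chart $Z$ at $y$. Let $V\subset T_yZ$ be the tangent space of the fiber of $Z\to T$. It is the common kernel of the $\vartheta_i$, and $\tilde\sigma$ is non-degenerate on it. For $c\in\C^n$, write $v_c$, $u_c$ and $\vartheta_c$ for the corresponding linear combinations. Note that $v_c\in V$.

Suppose that $du_c=0$ at $y$. Restricting (\ref{e.ham}) to $V$ gives $v_c=0$. Then (\ref{e.ham}) gives $\vartheta_c=0$, so $c=0$. Since the $u_i$ generate the ideal of $M_\Psi$, this space is smooth of dimension $2n$ at $y$. Its tangent space $W$ is the common kernel of the $du_i$.

Let $w\in W$ be orthogonal to $W$ with respect to $\tilde\sigma$. Since $v_i\in W$, equation (\ref{e.ham}) gives $\vartheta_i(w)=0$. So $w\in V$. Also $\iota_w\tilde\sigma=du_c$ for some $c$, because this form vanishes on $W$. Restricting to $V$ gives $w=v_c$. Comparing with (\ref{e.ham}), we get $\vartheta_c=0$. Hence $c=0$ and $w=0$. Thus $\omega_\Psi$ is symplectic.

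On $M_\Psi$, equation (\ref{e.ham}) reads $\iota_{v_i}\omega_\Psi=\pi^*\vartheta_i$. So on a smooth fiber the $v_i$ form a frame of the tangent bundle, and they span an isotropic subspace. The family is flat and projective, and its fibers are connected by Proposition \ref{p.R} (a).
\end{proof}

This proves Theorem \ref{t.1} (i). The vector fields $H_\alpha$ of $\omega_\Psi$ are determined by $\vartheta$. By Lemma \ref{l.weak}, the germs of $M_\Psi$ therefore do not depend, up to isomorphism, on the choices made in (I).

\medskip
{\it (III) Classification.}
\medskip

\begin{lemma}\label{l.same}
The Liouville structure on $M_\Psi\to T$ defined by the primitive $(N_\Psi,\eta_\Psi)$, written in the frame $v_i$, is the one induced from $J$.
\end{lemma}

\begin{proof}
Each of the two structures defines a holomorphic map $T\to R$. On a smooth fiber, both are the flat bundle obtained by restricting $(N_\Psi,\eta_\Psi)$. Since $M_\Psi$ is smooth, its general fiber is smooth. So the two maps agree on a dense open set. They are equal because $R$ is separated.
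\end{proof}

\begin{proof}[Proof of Theorem \ref{t.1} {\rm(ii)}]
Let $\Psi\in\fm^3$, so that $T$ passes through $x$. By Lemma \ref{l.same}, $(N_\Psi,\eta_\Psi)$ induces the Liouville structure of $\bY$ on the central fiber. The class in Proposition \ref{p.prim} depends only on this structure, so $(N_\Psi,\eta_\Psi)$ is normalized. Thus $M_\Psi$ has marked fiber $\bY$.

Conversely, let $M'\to B'$ be a polarized germ with marked fiber $\bY$. By Corollary \ref{c.univ}, its family of marked fibers is induced by a map $\phi:B'\to J$. By Proposition \ref{p.theta} (3), $\phi^*\vartheta$ maps $TB'$ isomorphically onto $F$. So $\rho\circ\phi$ embeds $B'$ as a Lagrangian germ in $S$, and its tangent plane at $\rho(\phi(t))$ is $\lambda(\phi(t))$. This germ passes through the origin with tangent plane $\{dp=0\}$. It is therefore the graph of $d\Psi$ for a unique $\Psi\in\fm^3$, and $\phi=j^2\Psi$. Hence $M'\cong M_\Psi$ as polarized families. By Proposition \ref{p.theta} (3) and (\ref{e.ham}), the two symplectic forms define the same vector fields $H_\alpha$. By Lemma \ref{l.weak}, the germs are isomorphic.

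Suppose that $\Psi'=\Psi\circ\gamma$. Then $\gamma$ maps the image of $j^2\Psi'$ to that of $j^2\Psi$. It lifts to $\sY$, preserving $L$, $\fg$ and $\vartheta$. So $M_{\Psi'}\cong M_\Psi$ by Lemma \ref{l.weak}.

Finally, suppose that $M_\Psi\cong M_{\Psi'}$. Identify them by a map $h$ as in Lemma \ref{l.weak}. By the proof of that lemma, the symplectic forms differ by $f^*d\alpha$ for a $1$-form $\alpha$ on the base. So the normalized primitives differ by $f^*\alpha$, and they induce the same flat bundle on each smooth fiber. As in Lemma \ref{l.same}, the two families of marked fibers coincide. By Corollary \ref{c.univ}, the images of $j^2\Psi$ and $j^2\Psi'$ differ by an element of $\Gamma$. Hence so do $\Psi$ and $\Psi'$.
\end{proof}

\section{Periods and the discriminant}

In this section we prove Theorem \ref{t.1} (iii), give two applications, and compute $S$ in two examples.

\begin{proposition}\label{p.Delta}
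The family $\sY\to J$ is locally trivial along the fibers of $\rho$. Hence $J\setminus J^o=\rho^{-1}(\Delta)$ for a proper analytic subset $\Delta\subset S$. The class ${\bf a}$ descends to a multi-valued map from $S\setminus\Delta$ to the first cohomology of a smooth fiber, and this map is a local symplectomorphism.
\end{proposition}

\begin{proof}
Let $\xi$ be a nowhere vanishing vector field on $J$ with $\vartheta(\xi)=0$. In an adapted chart, we locally have $\tilde e_i(\xi)=v_i(\psi)$ on $\sY$ for some function $\psi$. Subtract $\psi\alpha$ from $\tilde\eta$, where $\alpha$ is a $1$-form on $J$ with $\alpha(\xi)=1$. This makes $\tilde e_i(\xi)=0$. Let $\tilde\xi$ be the lift of $\xi$ which is $\tilde\sigma$-orthogonal to the fibers of $U\times J\to J$. Modulo $I$ we have
$$\tilde\xi(u_i)\equiv\tilde\sigma(v_i,\tilde\xi)-\tilde e_i(\xi)\equiv0.$$
So $\tilde\xi$ preserves the ideal of $\sY$, and its flow gives the local triviality.

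In an adapted chart, the $v_i$ are independent exactly at the smooth points of the fibers. Thus $J\setminus J^o$ is the locus of singular fibers, and it is a union of fibers of $\rho$. The assertions on ${\bf a}$ follow from $\vartheta=\nabla{\bf a}$ and Theorem \ref{t.S}.
\end{proof}

Let $(a,a^D)$ be the values of ${\bf a}$ on a basis of the rational homology of a smooth fiber which is symplectic for the polarization. By Proposition \ref{p.Delta}, these are multi-valued Darboux coordinates on $S\setminus\Delta$. By Lemma \ref{l.same}, their restrictions to the graph of $d\Psi$ are the periods of a primitive of $\omega_\Psi$, that is, the action variables of $M_\Psi$. This completes the proof of Theorem \ref{t.1}.

In particular, the period matrix of the fiber over $(z,p,q)\in J^o$ is
\begin{equation}\label{e.period}
\theta(z,p,q)=\Big(\frac{\partial a^D}{\partial z}+\frac{\partial a^D}{\partial p}\,q\Big)\Big(\frac{\partial a}{\partial z}+\frac{\partial a}{\partial p}\,q\Big)^{-1},
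\end{equation}
and the period map of $M_\Psi$ is $\theta\circ j^2\Psi$. For fixed $(z,p)$, formula (\ref{e.period}) is a change of chart on a Lagrangian Grassmannian, so it is a local isomorphism in $q$.

\begin{corollary}\label{c.generic}
Let $f$ be a polarized germ and let $k\geq0$. There is a polarized germ $f'$ with the same marked fiber, isomorphic to $f$ as a family over the $k$-th infinitesimal neighborhood of $b$, with the following properties. Its period map is generically an immersion. Its very general fiber has endomorphism ring $\Z$ and, if $n\geq4$, is not isogenous to a Jacobian.
\end{corollary}

\begin{proof}
Write $f$ as $M_\Psi$ over a polydisk whose image under $j^2\Psi$ is relatively compact in $J$. Fix a point $z_0\neq0$ of this polydisk outside the discriminant. Choose a finite-dimensional space of polynomials in $\fm^{k+3}$ which maps isomorphically onto the space of $3$-jets at $z_0$ with zero $1$-jet. For small $P$ in this space, $M_{\Psi+P}$ is defined over the same polydisk and agrees with $M_\Psi$ to order $k$.

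By (\ref{e.period}), the period matrix at $z_0$ fills an open set as the Hessian of $P$ varies. So we can make it avoid any countable union of proper analytic subsets of the Siegel space. Fix such a Hessian. The derivative of the period map at $z_0$ is then
$$\frac{\partial\theta}{\partial q}\circ\big(C_0+\partial^3P(z_0)\big),$$
where $C_0:\C^n\to{\rm Sym}_n$ is a fixed linear map. It is injective when $\partial^3P(z_0)$ is a large multiple of the Fermat cubic. Hence it is injective for a general cubic, which can be taken arbitrarily small. The assertions near the origin follow by analytic continuation.
\end{proof}

\begin{corollary}\label{c.formal}
Suppose that the formal completions of two polarized germs along their central fibers are isomorphic, compatibly with $f$, $\omega$ and $L$. Then the germs are isomorphic.
\end{corollary}

\begin{proof}
Identify the completions. The two normalized primitives differ by a flat bundle on the completion. By the formal Poincar\'e lemma (\cite[IV, Theorem 1.1]{Ha}), this bundle is given by a class in $H^1(Y,\C)$. The class is zero by the normalization. So the primitives are formally isomorphic.

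The Liouville structure over an infinitesimal neighborhood of $b$ involves only a finite-order neighborhood of $Y$. Hence the two families of marked fibers are isomorphic over every infinitesimal neighborhood of $b$. By Corollary \ref{c.univ} and the finiteness of $\Gamma$, the potentials satisfy $\Psi'=\Psi\circ\gamma$ as formal power series for some $\gamma\in\Gamma$. Now apply Theorem \ref{t.1} (ii).
\end{proof}

The manifold $S$ can be recognized as follows. Suppose that $f$, together with $L$ and its primitive, is deformed with $n$ parameters. Corollary \ref{c.univ} gives a map of germs $B\times\C^n\to S$, and the symplectic form of $S$ pulls back to the extension of $\sum da_i\wedge da_i^D$. If this extension is non-degenerate at the origin, then the map is a local isomorphism. In the examples we do not ask that the Darboux coordinates linearize $\Gamma$.

\medskip
{\it Example I.}
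\medskip

Let $f$ be one of the stable fibrations $\tilde M/\Z^n$ of \cite[Section 4]{HO3}, with potential $\Psi_0$, and assume that it is projective. Normalize $\omega$ so that the cycles coming from $\tilde M$ have action variables $z_i$. Twisting the primitive by the flat bundle attached to $p\in{\rm Hom}(\Z^n,\C)$ gives, up to additive constants,
$$a_i=z_i,\qquad a_i^D=p_i+\frac{\partial\Psi_0}{\partial z_i}+\delta_{in}\frac{\ell}{2\pi\sqrt{-1}}(z_n\log z_n-z_n).$$
Here $\sum da_i\wedge da_i^D=\sum dz_i\wedge dp_i$. So $(z,p)$ are Darboux coordinates on $S$, and $\Delta=\{z_n=0\}$. For $M_\Psi$, formula (\ref{e.period}) becomes (\ref{e.HO}) with the potential $\Psi_0+\Psi$.

\medskip
{\it Example II.}
\medskip

Let $n=1$. Consider the elliptic surfaces $y^2=x^3+px+z$ over the $z$-disk, depending on a parameter $p$, with $\omega=dy\wedge dx$. The central fiber is a cuspidal cubic. The form $y\,dx$ has no residue at infinity, so it glues with a local holomorphic primitive there to a primitive of $\omega$. Up to sign, ${\bf a}=[y\,dx]$.

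The derivatives of $[y\,dx]$ with respect to $z$ and $p$ are $[dx/2y]$ and $[x\,dx/2y]$. Their cup product is a non-zero constant by Legendre's relation. So $S$ is the $(z,p)$-plane with the symplectic form of \cite{GV}, and $\Delta=\{4p^3+27z^2=0\}$. Here $\partial a/\partial p\neq0$, so the period (\ref{e.period}) is a fractional linear function of the Hessian of $\Psi$, whereas in the stable case it is an affine one.

\end{document}
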